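\documentclass{article}
\usepackage[a4paper,margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\A}{\mathbb A}
\newcommand{\g}{\mathfrak g}
\newcommand{\kk}{\mathfrak k}
\newcommand{\p}{\mathfrak p}
\newcommand{\dd}{\mathrm d}
\newcommand{\SO}{\mathrm{SO}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Hom}{Hom}

\title{Complete affine structures on vector bundles over arithmetic hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We use harmonic forms and an average over the commensurator to construct proper affine actions of cocompact arithmetic lattices in $\SO_0(n,1)$. The only input is one nonzero first cohomology class, on a finite-index subgroup, with coefficients in a nontrivial irreducible representation of $\SO_0(n,1)$. This condition is also necessary when the composition factors of the linear part come from $\SO_0(n,1)$.

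As the main application, every cocompact arithmetic lattice of $\mathrm{PO}(n,1)$ that is not of triality type acts properly on an affine space. The new cases are the lattices of the second type, which have no closed totally geodesic hypersurfaces and are not known to be cubulated. Each torsion-free lattice of this type in $\SO_0(n,1)$ is the fundamental group of a complete affine manifold diffeomorphic to a vector bundle over the hyperbolic quotient.
\end{abstract}

\tableofcontents

\section{Introduction}

A \emph{complete affine manifold} is a quotient of $\R^N$ by a group of affine transformations acting freely and properly discontinuously. Milnor~\cite{Milnor} asked whether such a group must be virtually polycyclic. Margulis~\cite{Margulis} answered negatively by constructing proper affine actions of free groups on $\R^3$. Since then it has been a basic problem to decide which groups act properly on an affine space; see the survey~\cite{DDGS}.

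Fundamental groups of closed hyperbolic manifolds are natural test cases. Throughout the paper $n\geqslant2$, and $G=\SO_0(n,1)$ is the group of orientation-preserving isometries of $\HH^n$. We recall how its arithmetic lattices arise.

\begin{definition}\label{defn:types}
Let $F$ be a totally real number field. Let $\mathbf G$ be an $F$-group which is $\SO(n,1)$ at one real place and compact at the others. A lattice commensurable with the group of integral points of $\mathbf G$ is
\begin{itemize}
\item of the \emph{first type} if $\mathbf G$ is the special orthogonal group of a quadratic form over $F$;
\item of the \emph{second type} if $\mathbf G$ is the special unitary group of a skew-Hermitian form over a quaternion division algebra with centre $F$.
\end{itemize}
\end{definition}

Lattices of the second type exist in every odd dimension $n\geqslant3$ and are always cocompact. For $n\neq3,7$, every arithmetic lattice is of the first or second type. For $n=7$ the remaining ones come from trialitarian forms of $D_4$, and are said to be of \emph{triality type}. We refer to~\cite{LM,BBKS} for this classification.

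Here is what is known about proper affine actions of cocompact lattices in $G$.
\begin{enumerate}
\item Closed surface groups do not act properly on $\R^3$, by Mess~\cite{Mess}. They do not act properly with irreducible Fuchsian linear part, by Labourie~\cite{Labourie}, or with Hitchin linear part, by Danciger--Zhang~\cite{DZ}.
\item Danciger--Gu\'eritaud--Kassel~\cite{DGK} proved that every right-angled Coxeter group acts properly on an affine space. The same then holds for every virtually special group. This covers surface groups, closed hyperbolic $3$-manifold groups by Agol~\cite{Agol}, and arithmetic lattices of the first type by Bergeron--Haglund--Wise~\cite{BHW}.
\item Bridgeman--Canary--Sambarino~\cite{BCS} obtained further proper affine actions of surface groups from bending deformations.
\end{enumerate}

These constructions rest on walls, that is, on subgroups of codimension one. For $n\geqslant5$, a manifold of the second type contains no closed totally geodesic hypersurface (see~\cite{BBKS}), and to our knowledge its fundamental group is not known to be virtually special. The results above therefore leave this family open.

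In this paper we give a construction that uses no walls. Let $K=\SO(n)$, and let $\g=\kk\oplus\p$ be the Cartan decomposition of the Lie algebra of $G$. All representations are real and finite-dimensional.

\begin{theorem}\label{thm:main}
Let $\Gamma<G$ be a torsion-free cocompact arithmetic lattice. Suppose that $\mathrm H^1(\Gamma_0,V)\neq0$ for a finite-index subgroup $\Gamma_0<\Gamma$ and a nontrivial irreducible representation $V$ of $G$. Then there are a finite $\Gamma$-set $I$ and an affine action of $\Gamma$ on an affine space $\A$ such that:
\begin{enumerate}
\item the linear part has an invariant subspace isomorphic to $\g$, with quotient $V^I$;
\item $\A$ is $\Gamma$-equivariantly diffeomorphic to the vector bundle $G\times_K(V^I\oplus\kk)$ over $\HH^n$.
\end{enumerate}
In particular, the action is free and properly discontinuous.
\end{theorem}

Here $\Gamma$ acts on $G\times_K(V^I\oplus\kk)$ by left multiplication on $G$ and by permuting $I$.

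The cohomology class contributes to the action at two orders. At first order it gives translations in $V$. At second order it gives translations in $\g$, and these drift in a definite direction along geodesics. Two things stand in the way: the second-order term may be obstructed by a cup product in $\mathrm H^2(\Gamma,\g)$, and the drift has to be positive along \emph{every} geodesic. We remove both by averaging over the commensurator of $\Gamma$.

Several ingredients have precedents. The relation between properness and uniformly signed Margulis invariants is due to Goldman--Labourie--Margulis~\cite{GLM}. Projecting an affine space to $\HH^n$ by the zeros of monotone vector fields is the method of Danciger--Gu\'eritaud--Kassel~\cite{DGK16,DGK}. The identity \eqref{eq:square} is a form of the integration by parts that gives the sign of the second variation of length in Wolf~\cite{Wolf} and Yao--Zhang~\cite{YZ}. Averages of Hecke translates are used in Burger--Sarnak~\cite{BS} and Venkataramana~\cite{Venky}.

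We now state the applications of Theorem~\ref{thm:main}.

\paragraph{A cohomological criterion}
Call an affine action of a lattice $\Gamma<G$ \emph{geometric} if, on some finite-index subgroup, every composition factor of its linear part is the restriction of a representation of $G$. The action in Theorem~\ref{thm:main} is geometric. Among such actions its hypothesis cannot be weakened.

\begin{corollary}\label{coro:criterion}
For a cocompact arithmetic lattice $\Gamma<G$, the following are equivalent:
\begin{enumerate}
\item $\Gamma$ has a proper geometric affine action;
\item $\mathrm H^1(\Gamma_0,V)\neq0$ for some finite-index subgroup $\Gamma_0$ and some nontrivial irreducible representation $V$ of $G$.
\end{enumerate}
\end{corollary}

The subgroup $\Gamma_0$ need not be a congruence subgroup.

\paragraph{Arithmetic hyperbolic manifolds}
Combining the criterion with non-vanishing theorems of Millson~\cite{Millson} and Li~\cite{Li}, we obtain our main application.

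\begin{corollary}\label{coro:bundle}
Let $M=\Gamma\backslash\HH^n$ be a closed orientable arithmetic hyperbolic manifold of the first or second type. Then the total space of some vector bundle over $M$ carries a complete affine structure.
\end{corollary}

\begin{corollary}\label{coro:all}
Every cocompact arithmetic lattice of $\mathrm{PO}(n,1)$ that is not of triality type acts properly discontinuously by affine transformations on some $\R^N$. The action can be chosen to preserve a flat pseudo-Riemannian metric.
\end{corollary}

\begin{remark}
We do not decide whether lattices of triality type act properly on an affine space. For geometric actions, Corollary~\ref{coro:criterion} reduces that question to one about first cohomology. The averaging argument needs a dense commensurator, so it does not apply to non-arithmetic lattices. We also have no bound on $N$ in terms of $n$.
\end{remark}

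\section{Harmonic forms and their squares}

In Sections 2 to 4 we fix $\Gamma$, $\Gamma_0$ and $V$ as in Theorem~\ref{thm:main}, and put $M=\Gamma\backslash\HH^n$.

\subsection{Forms with values in a flat bundle}

Let $B(Y,Y')=\frac12\operatorname{tr}(YY')$ on $\g$. This invariant form is negative definite on $\kk$ and positive definite on $\p$, and it induces the hyperbolic metric on $\HH^n=G/K$. Fix an orthonormal basis $e_1,\dots,e_n$ of $\p$. Then
\begin{equation}\label{eq:bracket}
B([e_i,e_j],[e_i,e_j])=-1\qquad(i\neq j).
\end{equation}
Choose an inner product $\langle\cdot,\cdot\rangle$ on $V$ for which $\kk$ acts by skew-symmetric maps and $\p$ by symmetric maps. We write $Y\cdot u$ for the action of $Y\in\g$ on $u\in V$, and $\partial_Y$ for the left-invariant derivative on $G$ in the direction $Y$.

Let $E$ be a representation of $G$. We describe an $E$-valued $j$-form $\alpha$ on $\HH^n$ by its \emph{frame function}. This is the $K$-equivariant map $a\colon G\to\Hom(\Lambda^j\p,E)$ defined by
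\[
\alpha_{gK}(g_*Y_1,\dots,g_*Y_j)=g\cdot a(g)(Y_1,\dots,Y_j).
\]
The group $G$ acts on $E$-valued forms through its actions on $\HH^n$ and on $E$. On frame functions this is left translation, $(\lambda a)(g)=a(\lambda^{-1}g)$. The $\Gamma$-invariant forms are the forms on $M$ with values in the flat bundle associated with $E$, and they compute $\mathrm H^*(\Gamma,E)$.

On frame functions, the exterior derivative is $\dd=D+T$, where
\begin{align*}
(Da)(Y_0,\dots,Y_j)&=\sum_i(-1)^i\,\partial_{Y_i}a(Y_0,\dots,\widehat{Y_i},\dots,Y_j),\\
(Ta)(Y_0,\dots,Y_j)&=\sum_i(-1)^i\,Y_i\cdot a(Y_0,\dots,\widehat{Y_i},\dots,Y_j).
\end{align*}

\begin{theorem}[{Matsushima--Murakami~\cite{MM}; see also~\cite[Chapters II and VII]{BW}}]\label{thm:MM}
Every class in $\mathrm H^1(\Gamma_0,V)$ is represented by a $\Gamma_0$-invariant form whose frame function $\omega$ satisfies
\begin{equation}\label{eq:harmonic}
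D\omega=0,\qquad e_i\cdot\omega(e_j)=e_j\cdot\omega(e_i)\ \text{ for all }i,j,\qquad\sum_ie_i\cdot\omega(e_i)=0 .
\end{equation}
\end{theorem}

The last two equations say that $T\omega=0$ and $T^*\omega=0$. From now on we fix a nonzero $\omega$ as in Theorem~\ref{thm:MM}, and denote by $\alpha$ the corresponding closed $V$-valued form.

For $u\in V$, put $u^\flat=\langle u,\cdot\rangle\in V^*$. The map $u\mapsto u^\flat$ is $K$-equivariant, and $Y\cdot u^\flat=-(Y\cdot u)^\flat$ for $Y\in\p$. So $\omega^\flat$ is the frame function of a $\Gamma_0$-invariant $V^*$-valued form $\beta$. This form is closed, because
\[
(D+T)(\omega^\flat)=(D\omega-T\omega)^\flat=0.
\]

\subsection{The square of a harmonic form}

Define a $G$-equivariant bilinear map $\mu\colon V\times V^*\to\g$ by
\[
B(\mu(u,\varphi),Y)=\varphi(Y\cdot u)\qquad(Y\in\g).
\]
The \emph{square} of $\omega$ is the closed, $\Gamma_0$-invariant, $\g$-valued $2$-form
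\[
\Omega(v,v')=\mu(\alpha(v),\beta(v'))-\mu(\alpha(v'),\beta(v)).
\]
We use the same letter for a $\g$-valued form and for its frame function.

\begin{lemma}\label{lem:trace}
The frame function $\Omega$ takes values in $\Hom(\Lambda^2\p,\kk)$, and
\[
\sum_{i,j}B\big(\Omega(e_i,e_j),[e_i,e_j]\big)=2\sum_{i,j}|e_j\cdot\omega(e_i)|^2 .
\]
The right-hand side does not vanish identically.
\end{lemma}

\begin{proof}
For $Y,Y'\in\p$ and $U\in\g$, the definition of $\mu$ gives
\[
B(\Omega(Y,Y'),U)=\langle U\cdot\omega(Y),\omega(Y')\rangle-\langle U\cdot\omega(Y'),\omega(Y)\rangle .
\]
This is zero for $U\in\p$, which proves the first assertion. For $U\in\kk$ it equals $2\langle U\cdot\omega(Y),\omega(Y')\rangle$. Write $\omega_i=\omega(e_i)$. Since the $e_i$ act symmetrically,
\[
\sum_{i,j}\langle[e_i,e_j]\cdot\omega_i,\omega_j\rangle
=\sum_{i,j}\langle e_j\cdot\omega_i,\,e_i\cdot\omega_j\rangle-\Big|\sum_ie_i\cdot\omega_i\Big|^2 .
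\]
By \eqref{eq:harmonic}, this is $\sum_{i,j}|e_j\cdot\omega_i|^2$.

If that sum vanished everywhere, the values of $\omega$ would be killed by $\p$, hence by $\g=\p+[\p,\p]$. But $V$ has no nonzero invariant vector, and $\omega\neq0$.
\end{proof}

\subsection{The mean of the square}

Let $\overline\Omega\in\Hom(\Lambda^2\p,\kk)$ be the mean of $\Omega$ over $\Gamma_0\backslash G$. We regard it as a constant frame function, that is, as a $G$-invariant form.

\begin{lemma}\label{lem:mean}
There is $\kappa>0$ such that $\overline\Omega=-\dd\eta_0$, where $\eta_0$ is the $G$-invariant $\g$-valued $1$-form with frame function $\eta_0(Y)=\kappa Y$.
\end{lemma}

\begin{proof}
The tensor $\overline\Omega$ is $K$-invariant. Integrate the equation $D\Omega+T\Omega=0$ over $\Gamma_0\backslash G$. Left-invariant derivatives have mean zero, so $T\overline\Omega=0$:
\[
[Y,\overline\Omega(Y',Y'')]+[Y',\overline\Omega(Y'',Y)]+[Y'',\overline\Omega(Y,Y')]=0 .
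\]
Under the identification $\kk=\mathfrak{so}(\p)$, this is the first Bianchi identity. Thus $\overline\Omega$ is an $\SO(n)$-invariant algebraic curvature tensor on $\p$. It has constant sectional curvature, and so
\[
\overline\Omega(Y,Y')=-2\kappa[Y,Y']
\]
for some $\kappa\in\R$. By \eqref{eq:bracket},
\[
\sum_{i,j}B\big(\overline\Omega(e_i,e_j),[e_i,e_j]\big)=2\kappa\,n(n-1).
\]
The left-hand side is positive by Lemma~\ref{lem:trace}, so $\kappa>0$. Finally, $D\eta_0=0$ and $(T\eta_0)(Y,Y')=2\kappa[Y,Y']$.
\end{proof}

\section{Averaging over the commensurator}

Let $\Lambda<G$ be the commensurator of $\Gamma$. It is dense in $G$ because $\Gamma$ is arithmetic~\cite{Borel}. This is the only use of arithmeticity in the proof of Theorem~\ref{thm:main}.

Let $\mathcal T=\{\lambda\omega\mid\lambda\in\Lambda\}$ be the set of translates of $\omega$. Each $\sigma\in\mathcal T$ satisfies \eqref{eq:harmonic}. We write $\alpha_\sigma$, $\beta_\sigma$ and $\Omega_\sigma$ for the associated closed forms, so that
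\[
\lambda\alpha_\sigma=\alpha_{\lambda\sigma},\qquad\lambda\beta_\sigma=\beta_{\lambda\sigma},\qquad\lambda\Omega_\sigma=\Omega_{\lambda\sigma}.
\]
Every $\Gamma$-orbit in $\mathcal T$ is finite, since $\lambda\omega$ is fixed by $\lambda\Gamma_0\lambda^{-1}$. Put
\[
C_0=\sup\{|\omega(g)(Y)|^2\mid g\in G,\ Y\in\p,\ B(Y,Y)=1\}<\infty .
\]
All elements of $\mathcal T$ obey the same bound.

A \emph{weight} is a finitely supported $\Gamma$-invariant function $c\colon\mathcal T\to\R$. It is a \emph{probability weight} if it is nonnegative with sum $1$. For a weight $c$ we put
\[
\Omega_c=\sum_\sigma c(\sigma)\,\Omega_\sigma,\qquad c^-=\sum_{c(\sigma)<0}|c(\sigma)| .
\]
Then $\Omega_c$ is a closed $\Gamma$-invariant form. The goal of this section is the following statement.

\begin{proposition}\label{prop:weight}
There are a weight $c$ and a $\Gamma$-invariant $\g$-valued $1$-form $\eta$ such that $\dd\eta=-\Omega_c$ and
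\begin{equation}\label{eq:positive}
B(\eta(g)(H),H)-C_0\,c^-\geqslant\frac\kappa2
\end{equation}
for every $g\in G$ and every unit vector $H\in\p$.
\end{proposition}

\subsection{Convergence to the mean}

\begin{lemma}\label{lem:average}
There are probability weights $c_m$ such that $\Omega_{c_m}\to\overline\Omega$ in $C^\infty(\Gamma\backslash G)$.
\end{lemma}

\begin{proof}
Let $\mathcal C$ be the closure in $C^\infty(\Gamma\backslash G)$ of the set of all $\Omega_c$, with $c$ a probability weight. It is nonempty and convex. Left translation commutes with left-invariant derivatives, so each such derivative is bounded on $\mathcal C$ by the corresponding bound for $\Omega$. By the Arzel\`a--Ascoli theorem, $\mathcal C$ is compact.

Fix a Euclidean norm on $\Hom(\Lambda^2\p,\kk)$. Consider continuous functions on $G$, with values in this space, that are invariant under some lattice $\Gamma'$ commensurable with $\Gamma$. Their mean and their $L^2$ norm, for the invariant probability measure on $\Gamma'\backslash G$, do not depend on $\Gamma'$. Both are preserved by $\Lambda$. In particular, every element of $\mathcal C$ has mean $\overline\Omega$.

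By compactness and strict convexity, $\mathcal C$ has a unique element $\Theta$ of least $L^2$ norm. For $\lambda\in\Lambda$, put $\Gamma_\lambda=\Gamma\cap\lambda\Gamma\lambda^{-1}$, and define an operator on $\Gamma$-invariant functions by
\[
P_\lambda\Psi=\frac1{[\Gamma:\Gamma_\lambda]}\sum_{\gamma\in\Gamma/\Gamma_\lambda}\gamma\lambda\Psi .
\]
If $c$ is a probability weight, then $P_\lambda\Omega_c=\Omega_{c'}$, where $c'$ is the probability weight obtained by averaging the functions $\gamma\lambda c$. Hence $P_\lambda$ preserves $\mathcal C$.

Each summand $\gamma\lambda\Theta$ has the same norm as $\Theta$. So $\|P_\lambda\Theta\|\leqslant\|\Theta\|$, and therefore $P_\lambda\Theta=\Theta$. By strict convexity all the summands are equal, which gives $\lambda\Theta=\Theta$. Thus $\Theta$ is continuous and invariant under the dense subgroup $\Lambda$. It is therefore constant, and equal to its mean $\overline\Omega$.
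\end{proof}

\subsection{Removing the obstruction}

The classes $[\Omega_{c_m}]$ tend to zero, but they need not vanish. We correct them using weights with a small negative part.

\begin{proof}[Proof of Proposition~\ref{prop:weight}]
The space $\mathrm H^2(\Gamma,\g)$ is finite-dimensional. Choose probability weights $c^{(1)},\dots,c^{(r)}$ such that the classes $[\Omega_{c^{(j)}}]$ form a basis of the span of all the classes $[\Omega_c]$, with $c$ a probability weight. Let $c_m$ be as in Lemma~\ref{lem:average}, and write
\[
[\Omega_{c_m}]=\sum_{j=1}^rb_{m,j}\,[\Omega_{c^{(j)}}].
\]
By Hodge theory on the closed manifold $M$, the class of a closed form depends continuously on the form. The form $\overline\Omega$ is exact by Lemma~\ref{lem:mean}. Hence $b_{m,j}\to0$ as $m\to\infty$.

Put $\widehat c_m=c_m-\sum_jb_{m,j}c^{(j)}$. Then
\[
\widehat c_m^{\,-}\leqslant\sum_j|b_{m,j}|\longrightarrow0 .
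\]
The forms $\Xi_m=\Omega_{\widehat c_m}-\overline\Omega$ are exact on $M$ and tend to zero in $C^\infty$. Let $\mathsf G$ be the Green operator for $\g$-valued forms on $M$. The $1$-forms $\zeta_m=\dd^*\mathsf G\,\Xi_m$ satisfy $\dd\zeta_m=\Xi_m$ and tend to zero uniformly.

Now set $\eta_m=\eta_0-\zeta_m$. By Lemma~\ref{lem:mean},
\[
\dd\eta_m=-\overline\Omega-\Xi_m=-\Omega_{\widehat c_m},
\]
and $B(\eta_m(g)(H),H)\to\kappa$ uniformly in $g$ and in the unit vector $H$. So $c=\widehat c_m$ and $\eta=\eta_m$ satisfy \eqref{eq:positive} for large $m$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

Fix $c$ and $\eta$ as in Proposition~\ref{prop:weight}. Let $I\subset\mathcal T$ be the support of $c$, a finite $\Gamma$-set.

\subsection{The affine space}

Let $\A$ be the set of tuples $s=((F_\sigma)_{\sigma\in I},Z)$ of smooth maps $F_\sigma\colon\HH^n\to V$ and $Z\colon\HH^n\to\g$ that solve
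\begin{equation}\label{eq:system}
\dd F_\sigma=\alpha_\sigma,\qquad\dd Z=\sum_{\sigma\in I}c(\sigma)\,\mu(F_\sigma,\beta_\sigma)+\eta .
\end{equation}
This is an inhomogeneous linear system, so its solutions form an affine space.

\begin{lemma}\label{lem:evaluation}
For every $x\in\HH^n$, evaluation at $x$ is an affine isomorphism $\A\to V^I\oplus\g$, depending smoothly on $x$.
\end{lemma}

\begin{proof}
The forms $\alpha_\sigma$ are closed and $\HH^n$ is simply connected. So the maps $F_\sigma$ exist and are determined by their values at $x$, which are arbitrary. The forms $\beta_\sigma$ are closed too, so the right-hand side of the second equation has exterior derivative $\Omega_c+\dd\eta=0$. Hence $Z$ exists and is determined by its value at $x$, which is again arbitrary.
\end{proof}

The group $\Gamma$ acts linearly on tuples of maps by
\[
(\gamma F)_\sigma(x)=\gamma\cdot F_{\gamma^{-1}\sigma}(\gamma^{-1}x),\qquad(\gamma Z)(x)=\Ad(\gamma)Z(\gamma^{-1}x).
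\]
Since $c$ and $\eta$ are $\Gamma$-invariant, this action preserves \eqref{eq:system}. We obtain an affine action of $\Gamma$ on $\A$.

Its linear part is the action on solutions of the homogeneous system, in which the $F_\sigma$ are constant. The solutions with all $F_\sigma=0$ have $Z$ constant. They form a subrepresentation isomorphic to $\g$, with quotient $V^I$. This proves assertion (1).

\subsection{A monotone vector field}

For $s\in\A$, consider the frame functions
\[
f_\sigma(g)=g^{-1}\cdot F_\sigma(gK),\qquad z(g)=\Ad(g^{-1})Z(gK).
\]
Define $w(g)\in\p$ by
\begin{equation}\label{eq:field}
B(w,Y)=B(z,Y)-\frac12\sum_{\sigma\in I}|c(\sigma)|\,\langle Y\cdot f_\sigma,f_\sigma\rangle\qquad(Y\in\p).
\end{equation}
The function $w$ is $K$-equivariant, so $W_s(gK)=g_*w(g)$ defines a vector field on $\HH^n$. It depends smoothly on $s$. Since $|c|$ is $\Gamma$-invariant,
\begin{equation}\label{eq:equivariance}
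W_{\gamma s}=\gamma_*W_s\qquad(\gamma\in\Gamma).
\end{equation}

\begin{proposition}\label{prop:monotone}
For every $s\in\A$ and every unit-speed geodesic $x(\tau)$ in $\HH^n$,
\[
\frac{\dd}{\dd\tau}\big\langle W_s(x(\tau)),x'(\tau)\big\rangle\geqslant\frac\kappa2 .
\]
\end{proposition}

\begin{proof}
Write $x(\tau)=g\exp(\tau H)K$, with $H\in\p$ a unit vector. Evaluate all frame functions along $g\exp(\tau H)$, and let a prime denote the derivative in $\tau$. The quantity to be differentiated is $B(w,H)$.

Put $u_\sigma=\sigma(H)\in V$, so that $|u_\sigma|^2\leqslant C_0$. The system \eqref{eq:system} gives
\[
f_\sigma'=u_\sigma-H\cdot f_\sigma,\qquad
z'=-[H,z]+\sum_\sigma c(\sigma)\,\mu(f_\sigma,u_\sigma^\flat)+\eta(H).
\]
Since $B([H,z],H)=0$, we get
\begin{equation}\label{eq:zprime}
B(z,H)'=\sum_\sigma c(\sigma)\,\langle H\cdot f_\sigma,u_\sigma\rangle+B(\eta(H),H).
\end{equation}

Let $Q_\sigma=\frac12\langle H\cdot f_\sigma,f_\sigma\rangle$. As $H$ acts symmetrically, $Q_\sigma'=\langle H\cdot f_\sigma,u_\sigma\rangle-|H\cdot f_\sigma|^2$. This yields
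\begin{align}
\langle H\cdot f_\sigma,u_\sigma\rangle-Q_\sigma'&=|H\cdot f_\sigma|^2\geqslant0,\label{eq:square}\\
\langle H\cdot f_\sigma,u_\sigma\rangle+Q_\sigma'&=|u_\sigma|^2-|u_\sigma-H\cdot f_\sigma|^2\leqslant C_0.\label{eq:upper}
\end{align}

By \eqref{eq:field} and \eqref{eq:zprime},
\[
B(w,H)'=B(\eta(H),H)+\sum_\sigma\Big(c(\sigma)\langle H\cdot f_\sigma,u_\sigma\rangle-|c(\sigma)|\,Q_\sigma'\Big).
\]
If $c(\sigma)>0$, the corresponding summand is nonnegative by \eqref{eq:square}. If $c(\sigma)<0$, it is at least $-C_0|c(\sigma)|$ by \eqref{eq:upper}. Therefore
\[
B(w,H)'\geqslant B(\eta(H),H)-C_0\,c^-\geqslant\frac\kappa2
\]
by \eqref{eq:positive}.
\end{proof}

\subsection{The fibration over hyperbolic space}

\begin{lemma}\label{lem:zero}
For every $s\in\A$, the field $W_s$ has exactly one zero $\pi(s)\in\HH^n$. The map $\pi\colon\A\to\HH^n$ is smooth and $\Gamma$-equivariant.
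\end{lemma}

\begin{proof}
Fix $o\in\HH^n$. By Proposition~\ref{prop:monotone}, the outward radial component of $W_s$ on the sphere of radius $R$ about $o$ is at least $\kappa R/2-|W_s(o)|$. For large $R$ the field points outward along this sphere, so it has a zero inside. Applying the same proposition to the geodesic through two zeros shows that the zero is unique.

The proposition also says that $\langle\nabla_vW_s,v\rangle\geqslant\frac\kappa2|v|^2$ for every tangent vector $v$. So the zero is nondegenerate, and $\pi$ is smooth by the implicit function theorem. Equivariance follows from \eqref{eq:equivariance}.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:main}]
Write $z=z_\kk+z_\p$ for the Cartan decomposition of $z$. Define
\[
\Psi\colon\A\longrightarrow G\times_K(V^I\oplus\kk),\qquad
\Psi(s)=\big[g,\,(f_\sigma(g))_{\sigma\in I},\,z_\kk(g)\big],\quad\text{where }gK=\pi(s).
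\]
By Lemma~\ref{lem:zero}, this map is well defined, smooth and $\Gamma$-equivariant.

Conversely, take a point $[g,(f_\sigma),z_\kk]$ of the bundle. Formula \eqref{eq:field} determines a unique $z_\p\in\p$ for which $w=0$, and $z_\p$ is a quadratic function of $(f_\sigma)$. By Lemma~\ref{lem:evaluation}, exactly one $s\in\A$ has frame values $((f_\sigma),z_\kk+z_\p)$ at $g$. It depends smoothly on the given point, and $\pi(s)=gK$. This defines a smooth inverse of $\Psi$, which proves assertion (2).

Finally, $\Gamma$ acts freely and properly discontinuously on $\HH^n$, hence also on $\A$.
\end{proof}

\section{Applications}

We first record the standard passage to finite extensions.

\begin{lemma}\label{lem:induction}
Let $\Gamma_1$ have finite index in a group $\Gamma$. If $\Gamma_1$ has a proper affine action, then so does $\Gamma$. If $\Gamma$ is a lattice in $G$ and the action of $\Gamma_1$ is geometric, then that of $\Gamma$ can be taken to be geometric.
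\end{lemma}

\begin{proof}
Let $\Gamma_1$ act properly on $\A$. The maps $\phi\colon\Gamma\to\A$ with $\phi(\gamma_1\gamma)=\gamma_1\phi(\gamma)$ for all $\gamma_1\in\Gamma_1$ form a finite-dimensional affine space. The group $\Gamma$ acts on it affinely by right translation. Evaluation at the identity is $\Gamma_1$-equivariant, so $\Gamma_1$ acts properly, and hence so does $\Gamma$.

On a finite-index normal subgroup contained in $\Gamma_1$, the new action is a product of conjugates of the old one by elements of $\Gamma$. This gives the last assertion.
\end{proof}

\subsection{A cohomological criterion}

\begin{proof}[Proof of Corollary~\ref{coro:criterion}]
Assume (2). Restriction to a finite-index subgroup is injective on cohomology with real coefficients, so we may take $\Gamma_0$ torsion-free. Theorem~\ref{thm:main} gives a proper affine action of $\Gamma_0$. It is geometric, since a finite-index subgroup acts trivially on $I$. Lemma~\ref{lem:induction} then gives (1).

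Now assume that (2) fails, and let $\Gamma$ act geometrically on $\R^N$. Realize $\R^N$ as the affine hyperplane $\{\theta=1\}$ in a linear representation $E=\R^{N+1}$, where $\theta$ is an invariant linear form. Choose a finite-index subgroup $\Gamma_0$ on which every composition factor of $E$ is the restriction of an irreducible representation of $G$.

For every nontrivial irreducible representation $V$ of $G$, we have
\[
\operatorname{Ext}^1_{\Gamma_0}(\R,V)=\mathrm H^1(\Gamma_0,V)=0,\qquad
\operatorname{Ext}^1_{\Gamma_0}(V,\R)=\mathrm H^1(\Gamma_0,V^*)=0 .
\]
By induction on length, there are no nontrivial extensions, in either order, between a module with only trivial composition factors and one whose composition factors are all such representations $V$. It follows that $E=E_0\oplus E_1$ as a $\Gamma_0$-module, where $E_0$ has only trivial composition factors and $E_1$ has none.

The form $\theta$ vanishes on $E_1$. So $E_0\cap\{\theta=1\}$ is a nonempty invariant affine subspace of $\R^N$. The group $\Gamma_0$ acts on $E_0$ by unipotent maps, hence through a nilpotent quotient. Since $\Gamma_0$ contains a nonabelian free group, the kernel is infinite. This kernel fixes a point of $\R^N$, so the action is not proper.
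\end{proof}

\subsection{Arithmetic hyperbolic manifolds}

We use two known non-vanishing results. The first comes from totally geodesic hypersurfaces and the second from theta series. In both, $\R^{n,1}$ is the standard representation.

\begin{theorem}[Millson~\cite{Millson}; see also Johnson--Millson~\cite{JM}]\label{thm:Millson}
A cocompact arithmetic lattice of the first type in $\SO_0(n,1)$ has a finite-index subgroup $\Gamma_0$ with $\mathrm H^1(\Gamma_0,\R^{n,1})\neq0$.
\end{theorem}

\begin{theorem}[Li~\cite{Li}]\label{thm:Li}
Let $n\geqslant9$. An arithmetic lattice of the second type in $\SO_0(n,1)$ has a finite-index subgroup $\Gamma_0$ with $\mathrm H^1(\Gamma_0,\R^{n,1})\neq0$.
\end{theorem}

Theorem~\ref{thm:Li} is a special case of Li's non-vanishing theorem for arithmetic quotients of classical groups. We need it only for arbitrarily large $n$, because proper actions restrict to subgroups.

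\begin{proof}[Proof of Corollary~\ref{coro:bundle}]
By Theorem~\ref{thm:main}, it suffices to verify condition (2) of Corollary~\ref{coro:criterion} for $\Gamma$. If $\Gamma$ is of the first type, this is Theorem~\ref{thm:Millson}.

Suppose that $\Gamma$ is of the second type. By Proposition~\ref{prop:embed}, there are $n'\geqslant9$ and a lattice $\Gamma'<\SO_0(n',1)$ of the second type that contains a finite-index subgroup $\Gamma_1$ of $\Gamma$, through a standard embedding $\SO_0(n,1)\subset\SO_0(n',1)$. By Theorem~\ref{thm:Li} and Corollary~\ref{coro:criterion}, the group $\Gamma'$ has a proper geometric affine action.

The restriction of this action to $\Gamma_1$ is proper. It is also geometric, since representations of $\SO_0(n',1)$ restrict to sums of irreducible representations of $\SO_0(n,1)$. Applying Corollary~\ref{coro:criterion} to $\Gamma_1$ gives the required cohomology class.
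\end{proof}

\begin{proof}[Proof of Corollary~\ref{coro:all}]
By Selberg's lemma and Lemma~\ref{lem:induction}, to find a proper affine action we may assume that the lattice is torsion-free and contained in $G$. If $n\neq3$, it is of the first or second type, and Corollary~\ref{coro:bundle} applies. If $n=3$, the existence of a proper action is known from~\cite{Agol,DGK}.

Given a proper affine action on $\R^N$ with linear part $L$, let $\gamma$ act on $\R^N\times(\R^N)^*$ by
\[
(x,\varphi)\longmapsto(\gamma x,\varphi\circ L(\gamma)^{-1}).
\]
This action is proper, because it projects equivariantly onto the original one. It preserves the flat metric of signature $(N,N)$ given by the duality pairing.
\end{proof}

\appendix

\section{Raising the dimension of a lattice of the second type}

For completeness, we prove the elementary embedding statement used above.

\begin{proposition}\label{prop:embed}
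Let $\Gamma<\SO_0(n,1)$ be an arithmetic lattice of the second type, and let $s\geqslant1$. Then a finite-index subgroup of $\Gamma$ is contained in a cocompact arithmetic lattice of the second type in $\SO_0(n+2s,1)$, through a standard embedding.
\end{proposition}

\begin{proof}
Let $\Gamma$ be defined by a skew-Hermitian form $h$ over a quaternion division algebra $\mathcal D$ with centre $F$. The algebra $\mathcal D$ splits at every real place $v$, since otherwise $\mathrm{SU}(h)$ would be of type $\SO^*$ there. Fix isomorphisms $\mathcal D\otimes_FF_v\cong\mathrm M_2(\R)$.

Under Morita equivalence, a skew-Hermitian form of rank $r$ over $\mathrm M_2(\R)$ corresponds to a real quadratic form of dimension $2r$. The correspondence respects orthogonal sums and identifies the unitary group with the orthogonal group. The rank-one form $\langle a\rangle$, with $a$ traceless, corresponds to the binary form $x\mapsto\det(x,ax)$. This binary form is positive definite for $a$ in a nonempty open set, and negative definite for $a$ in the opposite set.

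Let $h_v$ be the quadratic form attached to $h$ at $v$. There are signs $\epsilon_v$ such that $\epsilon_vh_v$ has signature $(n,1)$ at one place $v_0$ and is positive definite at the others. By weak approximation, there is a pure quaternion $a\in\mathcal D$ such that $\epsilon_v\langle a\rangle_v$ is positive definite at every real place. Put
\[
h'=h\perp\langle a\rangle\perp\dots\perp\langle a\rangle,
\]
with $s$ copies of $\langle a\rangle$. Then $\epsilon_vh'_v$ has signature $(n+2s,1)$ at $v_0$ and is positive definite elsewhere.

The form $h'$ is anisotropic over $\mathcal D$. Indeed, an isotropic vector would give a totally isotropic plane for $h'_{v_0}$, which has Witt index one. So the integral points of $\mathrm{SU}(h')$ define a cocompact lattice of the second type. The block-diagonal inclusion $\mathrm{SU}(h)\subset\mathrm{SU}(h')$ is defined over $F$, and hence maps a finite-index subgroup of $\Gamma$ into this lattice.
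\end{proof}

\begin{thebibliography}{99}
\bibitem{Agol} I. Agol, \emph{The virtual Haken conjecture}, with an appendix by I. Agol, D. Groves and J. Manning, Doc. Math. 18 (2013).
\bibitem{BBKS} M. Belolipetsky, N. Bogachev, A. Kolpakov and L. Slavich, \emph{Subspace stabilisers in hyperbolic lattices}, arXiv:2105.06897.
\bibitem{BHW} N. Bergeron, F. Haglund and D. Wise, \emph{Hyperplane sections in arithmetic hyperbolic manifolds}, J. London Math. Soc. 83 (2011).
\bibitem{Borel} A. Borel, \emph{Density and maximality of arithmetic subgroups}, J. Reine Angew. Math. 224 (1966).
\bibitem{BW} A. Borel and N. Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed., Amer. Math. Soc., 2000.
\bibitem{BCS} M. Bridgeman, R. Canary and A. Sambarino, \emph{Bending, entropy and proper affine actions of surface groups}, arXiv:2602.20146.
\bibitem{BS} M. Burger and P. Sarnak, \emph{Ramanujan duals II}, Invent. Math. 106 (1991).
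\bibitem{DDGS} J. Danciger, T. Drumm, W. Goldman and I. Smilga, \emph{Proper actions of discrete groups of affine transformations}, arXiv:2002.09520.
\bibitem{DGK16} J. Danciger, F. Gu\'eritaud and F. Kassel, \emph{Geometry and topology of complete Lorentz spacetimes of constant curvature}, Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016).
\bibitem{DGK} J. Danciger, F. Gu\'eritaud and F. Kassel, \emph{Proper affine actions for right-angled Coxeter groups}, Duke Math. J. 169 (2020).
\bibitem{DZ} J. Danciger and T. Zhang, \emph{Affine actions with Hitchin linear part}, Geom. Funct. Anal. 29 (2019).
\bibitem{GLM} W. Goldman, F. Labourie and G. Margulis, \emph{Proper affine actions and geodesic flows of hyperbolic surfaces}, Ann. of Math. 170 (2009).
\bibitem{JM} D. Johnson and J. Millson, \emph{Deformation spaces associated to compact hyperbolic manifolds}, in Discrete groups in geometry and analysis, Birkh\"auser, 1987.
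\bibitem{Labourie} F. Labourie, \emph{Fuchsian affine actions of surface groups}, J. Differential Geom. 59 (2001).
\bibitem{Li} J.-S. Li, \emph{Non-vanishing theorems for the cohomology of certain arithmetic quotients}, J. Reine Angew. Math. 428 (1992).
\bibitem{LM} J.-S. Li and J. Millson, \emph{On the first Betti number of a hyperbolic manifold with an arithmetic fundamental group}, Duke Math. J. 71 (1993).
\bibitem{Margulis} G. Margulis, \emph{Free properly discontinuous groups of affine transformations}, Dokl. Akad. Nauk SSSR 272 (1983).
\bibitem{MM} Y. Matsushima and S. Murakami, \emph{On vector bundle valued harmonic forms and automorphic forms on symmetric Riemannian manifolds}, Ann. of Math. 78 (1963).
\bibitem{Mess} G. Mess, \emph{Lorentz spacetimes of constant curvature}, Geom. Dedicata 126 (2007).
\bibitem{Millson} J. Millson, \emph{A remark on Raghunathan's vanishing theorem}, Topology 24 (1985).
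\bibitem{Milnor} J. Milnor, \emph{On fundamental groups of complete affinely flat manifolds}, Adv. Math. 25 (1977).
\bibitem{Venky} T. N. Venkataramana, \emph{Cohomology of compact locally symmetric spaces}, Compositio Math. 125 (2001).
\bibitem{Wolf} M. Wolf, \emph{The Weil--Petersson Hessian of length on Teichm\"uller space}, J. Differential Geom. 91 (2012).
\bibitem{YZ} Z. Yao and J. Zhang, \emph{Non-Hitchin Borel Anosov representations from surface groups to $\mathrm{SL}_{3k}\mathbb R$}, arXiv:2609.12809.
\end{thebibliography}

\end{document}
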